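\documentclass[11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsthm,esint,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\underline{\sc Step #1}: \emph{#2.}\ }
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\saw}{saw}
\DeclareMathOperator{\dist}{dist}

\title[The strain cost of mixing]{A Square-Root Law for the Strain Cost of Mixing,\\ and the Continuity Equation\\ with Fields of Bounded Deformation}
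\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We measure the cost of an incompressible flow on the torus $\T^d$ by the space-time $L^1$ norm of the symmetric gradient of its velocity. We prove that mixing half of the torus to scale $\eps$ costs at least $|\log\eps|^{1/2-o(1)}$ in every dimension, and we construct flows that do it at cost $|\log\eps|^{1/2+1/(2d)+o(1)}$. Hence $1/2$ is the sharp dimension-independent exponent. The lower bound applies in particular to the full gradient, that is, to Bressan's mixing problem, where only a bound of tower type was available. Its proof needs no smoothness, and it also shows that bounded solutions of the continuity equation are unique and Lagrangian for all divergence-free fields of bounded deformation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The continuity equation and the cost of mixing}
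Let $d\ge2$ and let $b:[0,1]\times\T^d\to\R^d$ be divergence-free. A density carried by $b$ obeys
\begin{equation}\label{e:pde}
\partial_t\varrho+\operatorname{div}(b\varrho)=0,\qquad \varrho(0,\cdot)=\varrho_0 .
\end{equation}
If $b$ is smooth and $\boldsymbol X$ is its flow, then
\begin{equation}\label{e:lag}
\varrho(t,\boldsymbol X(t,x))=\varrho_0(x).
\end{equation}
Solutions of this form are called Lagrangian. For rough fields, uniqueness and \eqref{e:lag} are closely tied to the speed at which a flow can create small scales.

Following Bressan \cite{Br}, we say that $b$ \emph{mixes to scale $\eps$} if the image under $\boldsymbol X(1,\cdot)$ of $\{0\le x_1\le1/2\}$ occupies between one third and two thirds of every ball of radius $\eps$. Write $Eb=\frac12(Db+Db^T)$ for the rate of strain, and set
\[
\mathcal C_d(\eps)=\inf\Big\{\int_0^1\!\!\int_{\T^d}|Eb|\,dx\,dt\ :\ b\text{ is smooth, divergence-free, and mixes to scale }\eps\Big\}.
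\]
Only $Eb$ enters the rate of change of the distance between two particles. Bressan's original problem has the larger quantity $|Db|$ in place of $|Eb|$, and he conjectured that this cost is at least $c|\log\eps|$.

\subsection{The Sobolev and $BV$ theories}
DiPerna and Lions \cite{DPL} proved that bounded solutions of \eqref{e:pde} are unique and Lagrangian for Sobolev fields. Ambrosio \cite{Am} extended this to $BV$ fields. For $Db\in L^1_tL^p_x$ with $p>1$, Crippa and De Lellis \cite{CDL} made the theory quantitative and obtained the logarithmic lower bound, which is optimal \cite{ACM,YZ}. Caravenna and Crippa \cite{CC} used those estimates to study merely integrable solutions. The range of integrability for which uniqueness holds is now known \cite{BCK,CS,Hu}.

Much less is known at $p=1$. The logarithmic bound holds for gradients in the Hardy space \cite{HSSS} and for shear flows \cite{Co}. For general $BV$ fields, the only quantitative result we know is due to Huysmans and Said \cite{HS}, and it bounds $1/\eps$ by a tower of exponentials. For fields of bounded deformation ($BD$), where $Eb$ is only a measure, even uniqueness has required further assumptions; see \cite{ACMa,ABRV}.

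\subsection{Main results}

\begin{theorem}\label{T:main}
Let $d\ge2$ and $\alpha<\frac12$, $\alpha'>\frac12+\frac1{2d}$. For all sufficiently small $\eps$,
\[
|\log\eps|^{\alpha}\ \le\ \mathcal C_d(\eps)\ \le\ |\log\eps|^{\alpha'} .
\]
\end{theorem}

Thus a lower bound $\mathcal C_d(\eps)\ge c|\log\eps|^\alpha$ holds in every dimension if $\alpha<1/2$, and fails in all large dimensions if $\alpha>1/2$.

\begin{remark}
Since $|Eb|\le|Db|$, the lower bound holds for Bressan's cost. For every $\gamma>0$, a field with $\iint|Db|\le K$ cannot mix below the scale $\exp(-C_{d,\gamma}(1+K)^{2+\gamma})$.
\end{remark}

The estimate behind the lower bound, Theorem~\ref{T:spread}, is valid for rough fields. It has the following consequence.

\begin{theorem}\label{T:BD}
Let $b\in L^1([0,1];BD(\T^d))$ be divergence-free. Then $b$ has a unique measure-preserving flow $\boldsymbol X$, up to null sets. For every $\varrho_0\in L^\infty$, problem \eqref{e:pde} has a unique bounded weak solution, and this solution satisfies \eqref{e:lag}.
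\end{theorem}

\subsection{Examples of fast mixing}
Bou-Rabee and Cooperman \cite{BC} have very recently disproved Bressan's conjecture by combining discontinuous shears with rotations. Our construction also uses discontinuous shears. It relies on the fact that rigid rotations have no strain, so it gives no new upper bound for the full gradient. To our knowledge, no earlier construction reaches exponents close to $1/2$ for either cost. We leave the following open.

\begin{question}
What is the exact exponent in a fixed dimension? Is it the same for $|Eb|$ and $|Db|$?
\end{question}

\subsection{Strategy of the proof}
Let $K$ be the cost and mark the particles of one colour. If there are many more than $K^2$ scales, a pigeonhole argument finds one with two properties. First, the direction of $Eb$ is almost constant in space. This is an instance of quantitative differentiation, compare \cite{CKN}. Second, after a few marks are removed, the strain in a space-time region is essentially at most $K$ times the volume of marked particles that visit it. This comes from a minimization over sets of trajectories.

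Marked particles need strain in order to enter an unmarked ball, and strain in turn needs marked particles. We show that the boundary of the invaded region is nearly convex and improve its flatness step by step, in the manner of De Giorgi. Each step increases the strain that the invasion requires, until it exceeds $K$.

For the upper bound we refine a striped pattern by motions that are almost rigid away from flat faults. The slip along each fault is replaced by a small copy of a mixing flow built earlier. In this way the same strain works at many scales. The main extra expense is moving material to the faults, and a volume $\theta$ can be moved at cost about $\theta^{1-1/d}$.

Section~\ref{S:point} contains pointwise estimates, Section~\ref{S:barrier} the local result on invasions, and Section~\ref{S:constr} the construction. The lower bound and Theorem~\ref{T:BD} are proved in Section~\ref{S:appl}. Constants $c,C$ depend only on $d$ unless a subscript says otherwise. Choices depending on a parameter are always made measurably.

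\section{Fields with an almost constant direction of strain}\label{S:point}

In this section $u\in C^3(\overline{B_4};\R^d)$ is divergence-free. We recall the Korn--Poincar\'e inequality \cite{Te}: if $u$ is orthogonal in $L^2(B_{1/2})$ to the infinitesimal rigid motions, then
\begin{equation}\label{e:korn}
\int_{B_s}|u|\le C\int_{B_s}|Eu|\qquad\text{for }\tfrac12\le s\le4 .
\end{equation}

Let $M$ be a symmetric traceless matrix with Hilbert--Schmidt norm $|M|=1$. The \emph{excess} relative to $M$ is $e=|Eu|-M:Eu\ge0$. It satisfies
\begin{equation}\label{e:exc}
\big|Eu-|Eu|M\big|^2=2|Eu|\,e .
\end{equation}
If $\theta$ is a unit vector and $\pm M\theta\cdot\theta\ge\beta>0$, then $\pm Eu\,\theta\cdot\theta\ge\beta|Eu|-\sqrt{2|Eu|e}\ge-e/(2\beta)$. Integrating along a segment gives
\begin{equation}\label{e:mono}
\pm M\xi\cdot\xi\ge\beta|\xi|^2\quad\Longrightarrow\quad
\pm\big(u(x+\xi)-u(x)\big)\cdot\xi\ge-\frac{|\xi|^2}{2\beta}\int_0^1e(x+s\xi)\,ds .
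\end{equation}
We call a unit vector $\theta$ \emph{steep} if $\theta\cdot e_d\ge1/2$.

\begin{lemma}\label{L:max}
\emph{(i)} Given $s>0$ and an open set $V\subset B_4$, there is $g\ge0$ with $\int g\le Cs\int_Ve$ such that
\[
|u(x)|\le C\fint_{B_s(x)}|u|+g(x)\qquad\text{whenever }B_s(x)\subset V.
\]
\emph{(ii)} There are steep vectors $\theta_1,\dots,\theta_d$, depending only on $M$, such that
\[
|u(x)|\le C\sum_j\int_{-s}^s\Big(\frac{|u|}s+e\Big)(x+r\theta_j)\,dr\qquad\text{whenever }B_s(x)\subset B_4 .
\]
\end{lemma}

\begin{proof}
By compactness there is a spherical cap of radius $c$, made of steep vectors, on which $|M\theta\cdot\theta|\ge c$. For $\theta$ in this cap and $s/2<r<s$, apply \eqref{e:mono} with $\xi=\pm r\theta$ to get
\[
|u(x)\cdot\theta|\le|u(x+r\theta)|+|u(x-r\theta)|+C\int_{-s}^se(x+r'\theta)\,dr' .
\]
For (i), average over $r$ and $\theta$. For (ii), average over $r$ and sum over $d$ uniformly independent vectors of the cap.
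\end{proof}

For orthonormal $a,n$ put $M_{a,n}=(a\otimes n+n\otimes a)/\sqrt2$. When $M=M_{a,n}$, bounds propagate along hyperplanes orthogonal to $n$.

\begin{lemma}\label{L:plane}
Let $M=M_{a,n}$, $0<\beta\le1$, $0<r\le R$, and let $V\subset B_4$ be convex. Put
\[
P(z)=\{z+\xi'+sn:\ \xi'\perp n,\ |\xi'|<r,\ |s|<\beta r\}.
\]
There is $g\ge0$ with $\int g\le C_{R/r}\,R\beta^{-1}\int_Ve$ such that
\[
\big|u(x)-(u(x)\cdot n)n\big|\le C\frac Rr\fint_{P(z)}|u|+C\beta|u(x)\cdot n|+g(x)
\]
whenever $x\in V$, $P(z)\subset V$, $x-z\perp n$ and $|x-z|\le R$.
\end{lemma}

\begin{proof}
The disc of centre $z-x$ and radius $r$ in $n^\perp$ contains a disc $\Delta$ of radius $r/4$ on which $|a\cdot\xi'|\ge r/2$. For $\xi'\in\Delta$ and $\beta r/2<s<\beta r$, let $\xi_\pm=\xi'\pm sn$. The two numbers $M\xi_\pm\cdot\xi_\pm$ have opposite signs and modulus at least $\beta r^2/4$. So \eqref{e:mono} gives
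\[
|u(x)\cdot\xi'|\le\beta r|u(x)\cdot n|+\sum_\pm\Big(3R\,|u(x+\xi_\pm)|+C_{R/r}\frac{R^2}\beta\int_0^1(e\one_V)(x+s'\xi_\pm)\,ds'\Big).
\]
Average over $\xi'$ and $s$, and divide by $r$. The left side then controls the component of $u(x)$ orthogonal to $n$. In the last term, enlarge the set of averaging to $\{|\xi'|\le2R,\ |s|\le\beta r\}$, which does not depend on $x$ or $z$. This defines $g$, and Fubini's theorem bounds its integral.
\end{proof}

The next lemma is a quantitative relative of the structure theorems for singular parts in \cite{Al,DR}.

\begin{lemma}\label{L:struct}
Either $\int_{B_3}|Eu|\le C\int_{B_{1/2}}|Eu|$, or there are orthonormal $a,n$ such that the excess $e_0$ relative to $M_{a,n}$ satisfies $\int_{B_3}e_0\le C\int_{B_4}e$.
\end{lemma}

\begin{proof}
If $d=2$, then $M$ is already of the form $M_{a,n}$. Let $d\ge3$. Take $M=\operatorname{diag}(m_i)$ with $m_1$ the largest eigenvalue, $m_2$ the smallest, and $|m_3|\ge|m_j|$ for $j\ge3$. Then $m_1,-m_2\ge c$, and $|M-M_{a,n}|\le C|m_3|$ for $a,n=(e_1\pm e_2)/\sqrt2$.

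Let $\zeta=(16-|x|^2)_+$ and let $\zeta_0$ be the multiple of $(\frac14-|x|^2)_+$ with the same integral. The radial solution of $\Delta\phi=\zeta-\zeta_0$ vanishing outside $B_4$ satisfies $|D^2\phi|\le C\zeta$. Put $N=\int\zeta|Eu|$ and $N_j=\int|Eu|\,\partial_{jj}\phi$. Test the identity $\partial_{jj}(Eu)_{ii}+\partial_{ii}(Eu)_{jj}=2\partial_{ij}(Eu)_{ij}$ with $\phi$. By \eqref{e:exc},
\[
|m_iN_j+m_jN_i|\le C\mathcal R\quad(i\ne j),\qquad\text{where }\mathcal R=\Big(N\int_{B_4}e\Big)^{1/2}.
\]
Since
\[
2m_2m_3N_1=m_2(m_1N_3+m_3N_1)-m_1(m_2N_3+m_3N_2)+m_3(m_1N_2+m_2N_1),
\]
we get $|m_3N_1|\le C\mathcal R$, and then $|m_3N_j|\le C\mathcal R$ for every $j$. Hence $|m_3|\big(N-\int\zeta_0|Eu|\big)\le C\mathcal R$.

If $N\le2\int\zeta_0|Eu|$, the first alternative holds. Otherwise $m_3^2N\le C\int e$, and the second alternative follows from $e_0\le2e+|Eu|\,|M-M_{a,n}|^2$.
\end{proof}

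\section{The barrier theorem}\label{S:barrier}

Fix $0<\gamma<1/2$ and $P=2d+7$. For a large number $\Lambda$ put $\delta=\Lambda^{-\gamma}$ and $h=15\Lambda^{-P}$. On $[t_*,t^*]\times B_4$ we are given a divergence-free field $u\in L^1_tC^3_x$, an integrable field $\tilde u$ and an integrable function $w\ge0$.

We are also given a measure space of \emph{particles}, whose measure we call volume. Particles move continuously and solve $\dot x=u+\tilde u$ while in $B_4$. At each time, those in $B_4$ are distributed according to Lebesgue measure. A measurable set of particles is \emph{marked}. We assume the following.
\begin{itemize}
\item[(A1)] At each time, $u$ is orthogonal in $L^2(B_{1/2})$ to the infinitesimal rigid motions.
\item[(A2)] $\iint|Eu|\le\delta\Lambda$, \ $\iint w\le\delta$, \ $\iint|\tilde u|\le\Lambda^{1-P}$, \ and $\int\big(\int_{B_4}|Eu|-\big|\int_{B_4}Eu\big|\big)dt\le\delta/\Lambda$.
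\item[(A3)] No marked particle is in $B_4$ at time $t_*$.
\item[(A4)] For every open $\Omega\subset(t_*,t^*)\times B_4$,
\[
\iint_\Omega|Eu|\le2\Lambda\,\mathfrak m(\Omega)+\iint_\Omega w .
\]
Here $\mathfrak m(\Omega)$ is the volume of the marked particles that, at some time $t$, are within distance $h$ of the section $\Omega_t$.
\end{itemize}

\begin{theorem}\label{T:barrier}
If $\Lambda\ge\Lambda_0(d,\gamma)$, the marked particles in $B_{1/2}$ at time $t^*$ have volume at most $1/\Lambda$.
\end{theorem}

For the rest of the section we suppose that the conclusion fails. We use a small number $q$, to be fixed in terms of $d$ and $\gamma$, and we take $\Lambda$ large in terms of $q$.

\subsection{Boxes and line densities}
A \emph{box} of generation $i\ge0$ has a centre $x_0$, a unit axis $\nu$ with $|\nu-e_d|\le1/10$, and parameters
\[
\beta=\beta_i=q^{3+i/2},\qquad\ell=\beta^2,\qquad D=\beta\ell .
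\]
Its coordinates $y=(y',y_d)$ are given by $x=x_0+\ell y'+Dy_d\nu$ with $y'\perp\nu$. We set $Q_s=\{|y'|<s,\ |y_d|<s\}$. When a box and a time interval $I$ are fixed, we write
\[
\av G=\frac1D\int_I\int_{Q_{10}}G\,dy\,dt .
\]

Let $L_\theta f(x)=\int_\R f(x+s\theta)\,ds$, functions being extended by zero. A \emph{line density} is a finite sum of functions $L_{\theta(t)}f(t,\cdot)$ with $f\ge0$ and $\theta(t)$ steep. A steep line meets $Q_{10}$ in a segment of length at most $CD$. If the line meets $Q_9$, this length is at least $D$. Therefore
\begin{equation}\label{e:line}
\int_I\int_{Q_9}f\,dy\,dt\le\av{L_\theta f}\le C\int_I\int_{\R^d}f\,dy\,dt .
\end{equation}
Along a steep line $|dy'|\le3\beta|dy_d|$. Hence, if $F$ is $1$-Lipschitz and $G$ is a line density or a nonnegative function of time,
\begin{equation}\label{e:trace}
\int_{Q_9\cap\{|y_d-F(y')|\le s\}}G\,dy\le Cs\int_{Q_{10}}G\,dy .
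\end{equation}

\subsection{The first box}
At each time apply Lemma~\ref{L:struct} with $M$ the direction of $\int_{B_4}Eu$ (any $M$ if this integral vanishes). Call the time \emph{slow} if the first alternative holds. At the other times replace $M$ by $M_{a,n}$, and $e$ accordingly. From now on $e$ is restricted to $B_3$, so that $\iint e\le C\delta/\Lambda$.

Put $\tau_0=\beta_0^4$ and $B=B_{1-2\tau_0}$. By Lemma~\ref{L:max}(i), particles in $B_{1-\tau_0}$ have speed at most $C_q\int_{B_1}|u|+g+|\tilde u|$, where $\iint(g+|\tilde u|)\le C\delta/\Lambda$. Choose $\sigma_0$ with $C_q\sigma_0=\tau_0/4$. Let $I_0$ be the longest interval starting at $t_*$ on which $\iint_{B_1}|u|\le\sigma_0$.

A marked particle that comes within $h$ of $B$ during $I_0$ has travelled a distance $\tau_0/2$ in $B_{1-\tau_0}$. The integral of $g+|\tilde u|$ along its path is thus at least $\tau_0/4$. Such particles have volume at most $C_q\delta/\Lambda<1/\Lambda$. Since the theorem is assumed to fail, $I_0$ ends before $t^*$, and so $\int_{I_0}\int_{B_1}|u|=\sigma_0$. By (A4) and \eqref{e:korn},
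\begin{equation}\label{e:core}
v_*(t):=\int_B(|u|+|Eu|)\quad\text{satisfies}\quad\int_{I_0}v_*\le C_q\delta .
\end{equation}
Hence some ball of radius $3\tau_0$ centred on $\partial B_1$ carries $\iint|u|\ge c_q$ over $I_0$. Rotate coordinates so that its centre is $e_d$. The \emph{first box} has generation $0$, centre $e_d$ and axis $e_d$.

Let $T_0\subset I_0$ consist of the times that are not slow and at which $a$ or $n$ is normal to a hyperplane $x_d=p\cdot x'$ with $|p|\le\beta_0/100$. At these times we rename the vectors so that this one is $n$, with $n\cdot e_d>0$.

Let $t\in T_0$ and let $\theta_{i,\pm}$ be the direction of $n\pm\beta_ia$. Then $\pm M\theta_{i,\pm}\cdot\theta_{i,\pm}\ge\beta_i$. For $x\in Q_{10}$ and $0.9<s<1$, the points $x-s\theta_{i,\pm}$ lie in $B_{1/4}$. There Lemma~\ref{L:max}(i) gives $|u|\le Cv_*+g_*$, with $\int g_*\le C\int e$. Using \eqref{e:mono} with both signs and averaging in $s$, we obtain
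\begin{equation}\label{e:vert}
|u\cdot n|\le\beta_i|u|+v_0+H/\beta_i\qquad\text{on $T_0\times Q_{10}$, whenever }\beta_i\ge1/\Lambda .
\end{equation}
Here $v_0=Cv_*$, and $H$ is the line density
\[
H=C\one_{T_0}\sum_{\beta_i\ge1/\Lambda}\sum_\pm L_{\theta_{i,\pm}}(g_*+e)+L_{e_d}\Big(e+\frac w\Lambda+\frac{|Eu|}{\Lambda^2}\Big).
\]
The last term is included for later use.

\begin{definition}\label{D:breach}
Consider a box whose $Q_{10}$ is contained in that of the first box. We call it \emph{breached} if it comes with an interval $I=[t_-,t_+]\subset I_0$, a set $T\subset I\cap T_0$, a function $v(t)\ge v_0(t)$ and line densities $G,S$ such that:
\begin{itemize}
\item[(B1)] for $t\in T$, the hyperplanes orthogonal to $n(t)$ are the level sets of $y_d-p(t)\cdot y'$, with $|p(t)|\le1/100$;
\item[(B2)] for $t\in I\setminus T$, we have $|u\cdot\nu|+\beta|u|\le v+G$ on $Q_{10}$;
\item[(B3)] for $t\in I$, we have $\beta|u|\le S$ on $Q_{10}\cap\{y_d\le-2\}$;
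\item[(B4)] $\int_I\int_{Q_1}U\,dy\,dt\ge\sigma_*$, where $U=|u|/\ell$.
\end{itemize}
Let $m$ be the volume, in the coordinates $y$, of the marked particles in $Q_{10}$ at time $t_-$. The \emph{errors} of the box are
\[
\kappa_0=\delta,\quad\kappa_1=\Lambda\av H,\quad\kappa_2=\Lambda\beta\av G,\quad\kappa_3=\Lambda\beta m,\quad\kappa_4=\av S,\quad\kappa_5=\av v .
\]
\end{definition}

The constant $\sigma_*=\sigma_*(d,q)$ is the smaller of the two constants $c_q$ obtained for (B4) in the next two proofs.

\begin{lemma}\label{L:first}
The first box is breached, with all errors at most $C_q\delta\log\Lambda$.
\end{lemma}

\begin{proof}
Take $I=I_0$ and $T=T_0$. Then (B1) and (B4) hold by construction, and $m=0$. The set $Q_{10}\cap\{y_d\le-2\}$ lies in $B$. Integrating $\partial_\theta(u\cdot\theta)=Eu\,\theta\cdot\theta$ along a fixed basis of steep vectors gives (B3) with $S=C\sum_\theta L_\theta\big((|u|+|Eu|)\one_B\big)$.

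Let $t\notin T_0$. We claim that $|u|\le C_qv_*+g$ on $Q_{11}$, with $\int g\le C_q\int e$. At slow times this follows from \eqref{e:korn} and Lemma~\ref{L:max}(i). Otherwise $n=(n',n_d)$ has $|n'|\ge\beta_0/200$, and for $x\in Q_{11}$
\[
|x\cdot n|\le(1-|n'|^2/2)(1+11\beta_0^3)+11\beta_0^2|n'|\le1-c\beta_0^2 .
\]
So the ball of radius $\tau_0$ about $z=(x\cdot n)n$ lies in $B$. The same is true with $a$ in place of $n$. Apply Lemma~\ref{L:plane} to both hyperplanes, with $r=\tau_0/2$ and with $\beta$ a small dimensional constant. Adding the two inequalities proves the claim.

Now Lemma~\ref{L:max}(ii) gives (B2) with $v=C_qv_*$ and $G=C_q\sum_jL_{\theta_j}(g+e)$. The errors are bounded by \eqref{e:line}, \eqref{e:core} and (A2).
\end{proof}

\subsection{Improvement of flatness}
In the next lemma it is essential that $C_1$ does not depend on $q$.

\begin{lemma}\label{L:step}
There is $C_1=C_1(d)$ and, for each small $q$, a number $\bar\kappa>0$ with the following property. If a breached box has $\beta\ge1/\Lambda$ and errors at most $\bar\kappa$, then there is a breached box of the next generation with
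\[
\kappa_j'\le C_1\kappa_j+C_q\sum_{l<j}\kappa_l\qquad(0\le j\le5).
\]
Its axis satisfies $|\nu'-\nu|\le\beta$.
\end{lemma}

\begin{proof}
Integrals, volumes and the balls $B(y,s)$ refer to the coordinates $y$. Put $\tau=q^2$.

\step{1}{Comparison along hyperplanes}
There is a line density $G_1$, with $\Lambda\beta\av{G_1}\le C_q\kappa_1$, such that
\begin{equation}\label{e:harn}
U(y)\le C_q\int_{B(\tilde y,\tau)}U+\frac{v+G_1(y)}D
\end{equation}
whenever $t\in T$ and $y,\tilde y\in Q_8$ lie on the same hyperplane orthogonal to $n$.

Indeed, apply Lemma~\ref{L:plane} with $V=Q_9$, $r=c\tau\ell$, $R=20\ell$ and the present $\beta$. Bound $u\cdot n$ by \eqref{e:vert} and absorb the term $C\beta|u|$. Translating $y$ and $\tilde y$ together, we find that on $B(y,c\tau)$
\[
|u|\le C_q\int_{B(\tilde y,\tau)}|u|+Cv+CH/\beta+2g,\qquad\int g\le C_q\frac\ell\beta\int_{Q_9}e .
\]
Insert this in Lemma~\ref{L:max}(ii) with $s=c\tau D$, and multiply by $\beta/D$. Since $C\beta\le1$, we get \eqref{e:harn} with
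\[
G_1=C_q\sum_jL_{\theta_j}\Big(\Big(\frac{H+\beta g}D+\beta e\Big)\one_{Q_9}\Big).
\]
By \eqref{e:line}, $\av{G_1}\le C_q\av H/\beta$.

\step{2}{A convex barrier}
For $t\in T$ let $f(t,s)$ be the integral of $U$ over $Q_7\cap\{y_d-p(t)\cdot y'<s\}$. For $t\notin T$ put $f=0$ and $p=0$. Define
\[
\Psi_t(y)=\int_{t_-}^t\int_{-\infty}^{y_d-p(t')\cdot y'}f(t',s)\,ds\,dt' .
\]
This function is convex in $y$, nondecreasing in $y_d$ and $t$, and zero for $y_d\le-8$, $|y'|\le10$. Moreover $|\nabla'\Psi|\le\partial_d\Psi/100$. For a small $\sigma=\sigma(d,q)$, define $F_t(y')$ by
\[
\Psi_t\big(y',F_t(y')\big)=\sigma\big(5-F_t(y')\big).
\]
Then $F_t$ is concave and $\frac1{100}$-Lipschitz in $y'$. It is nonincreasing and absolutely continuous in $t$, with $F_{t_-}=5$ and $F_t\ge-8$ for $|y'|\le10$. Let
\[
\Omega=\{(t,y)\in I\times Q_6:\ y_d<F_t(y')-5\tau\}.
\]

Call a particle \emph{erratic} if the integral of $(G+G_1+H/\beta+|\tilde u|)\one_{Q_{10}}$ along its path over $I$ exceeds $\tau D/20$. We have $\av{|\tilde u|}\le\Lambda^{2d+5-P}\le\delta/\Lambda$. So erratic particles have volume at most $C_q(\kappa_0+\kappa_1+\kappa_2)/(\Lambda\beta)$. We claim:
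\begin{equation}\label{e:stay}
\begin{gathered}
\text{if $(t,y)\in\Omega$, a non-erratic particle that is in $B(y,\tau/4)$ at time $t$}\\
\text{is in $B(y,\tau)$ throughout $[t_-,t]$.}
\end{gathered}
\end{equation}
Its speed is $|\dot y|\le U+(|u\cdot\nu|+2|\tilde u|)/D$. At times outside $T$ this is controlled by (B2). At a time $t'\in T$, \eqref{e:vert} gives $|u\cdot\nu|\le2\beta|u|+v+H/\beta$, and \eqref{e:harn} gives
\[
U\le C_qf\big(t',y_d-p(t')\cdot y'+3\tau\big)+(v+G_1)/D\qquad\text{on }B(y,\tau).
\]
Since $f$ is nondecreasing in $s$, the integral of this value of $f$ over $[t_-,t]$ is at most $\Psi_t(y',y_d+4\tau)/\tau\le13\sigma/\tau$. Following the particle backward while it stays in $B(y,\tau)$, we see that it travels at most $C_q\sigma+4\kappa_5+3\tau/20$. We fix $\sigma$, and take $\bar\kappa$ small, so that this is less than $\tau/2$. This proves \eqref{e:stay}.

Since $h/D<\tau/4$, every particle counted in $\mathfrak m(\Omega)$ is erratic or is counted in $m$. Also $\iint_{Q_9}w\le\kappa_1$. Therefore (A4) gives
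\begin{equation}\label{e:solid}
\beta\iint_\Omega|Eu|\le C_q(\kappa_0+\dots+\kappa_3).
\end{equation}

\step{3}{The barrier recedes}
Let $\Omega'=\{(t,y)\in I\times Q_{10}:\ |y'|<5,\ y_d<F_t(y')-6\tau\}$. From a point of $\Omega'_t$ with $y_d>-2$, a steep segment going down to a height in $(-3,-2)$ stays in $\Omega_t$. Integrate $Eu$ along such segments, for a fixed basis of steep vectors, and use (B3). This gives
\begin{equation}\label{e:Sprime}
\beta|u|\le S':=S+C\sum_\theta L_\theta\Big(\frac{S\one_{Q_{10}}}D+\beta|Eu|\one_\Omega\Big)\qquad\text{on }\Omega' .
\end{equation}
By \eqref{e:line} and \eqref{e:solid},
\begin{equation}\label{e:Sbound}
\iint_{\Omega'}U\le\av{S'}\le C\kappa_4+C_q(\kappa_0+\dots+\kappa_3).
\end{equation}
For small $\bar\kappa$, (B4) shows that $\Omega'$ does not contain $I\times Q_1$. Hence $F_{t_+}<2$ on $\{|y'|<1\}$.

\step{4}{Most points are crossed by a flat piece of the barrier}
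Let $\bar y=(\bar y',z)$ with $|\bar y'|<1$ and $2<z<3$. Let $t_-'$ and $t_+'$ be the first times at which $F_t(\bar y')$ equals $z+20q^{3/2}$ and $z$, respectively, and put $I'=[t_-',t_+']$. Let $\Pi(y')=z+p'\cdot(y'-\bar y')$ be a supporting affine function of $F_{t_+'}$ at $\bar y'$. We call $\bar y$ \emph{flat} if
\begin{equation}\label{e:flat}
F_{t_+'}\ge\Pi-q^{3/2}\qquad\text{for }|y'-\bar y'|\le10^4q .
\end{equation}

Put $s=2\cdot10^4q$ and $\Theta_t(y')=\fint_{|\xi|<s}\big(F_t(y')-F_t(y'+\xi)\big)\,d\xi\ge0$. A nonnegative convex function on a ball is bounded on the half ball by $C$ times its mean. So $\bar y$ is flat if $\Theta_{t_+'}(\bar y')\le cq^{3/2}$.

Let $\chi\ge0$ be a fixed cutoff, equal to $1$ on $\{|y'|\le1\}$ and supported in $\{|y'|\le2\}$. Changing variables from $z$ to $t$ gives
\[
\int\Theta_{t_+'}(\bar y')\,d\bar y\le-\iint\fint_{|\xi|<s}\chi(y')\big(F_t(y')-F_t(y'+\xi)\big)\partial_tF_t(y')\,d\xi\,dy'\,dt .
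\]
Replacing $\chi(y')$ by $\chi(y'+\xi/2)$ changes the right side by $O(s^2)$, because $\int|\partial_tF|\,dt\le13$. After this replacement, symmetry shows that the integral in $(y',\xi)$ equals
\[
\frac14\frac d{dt}\int\fint_{|\xi|<s}\chi(y'+\xi/2)\,|F_t(y')-F_t(y'+\xi)|^2\,d\xi\,dy' .
\]
Its time integral is also $O(s^2)$. Thus the points that are not flat have measure at most $Cq^{1/2}$, and the flat points have measure at least $c$.

For flat $\bar y$ and $|y'-\bar y'|\le12q$, concavity, monotonicity in time and \eqref{e:flat} give
\begin{equation}\label{e:sandwich}
F_{t_-'}\ge\Pi+19q^{3/2},\qquad\Pi-q^{3/2}\le F_t\le\Pi+41q^{3/2}\quad\text{for }t\in I' .
\end{equation}

\step{5}{Each flat point gives a breached box}
Take the box of the next generation centred at $\bar y$, with axis $\nu'$ normal to the graph of $\Pi$. Denote its cylinders by $Q'_s$. Since $\beta\le q^3$,
\[
Q'_{10}\subset\{|y'-\bar y'|<11q,\ |y_d-\Pi(y')|<11q^{3/2}\}.
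\]
Let $T'=\{t\in T\cap I':|p(t)-p'|\le q^{1/2}/200\}$. Then (B1) holds. By \eqref{e:sandwich}, (B3) holds with $S'$.

At times outside $T$, (B2) is inherited from the old box, because $|\nu'-\nu|+\beta'\le\beta$. Let $t\in(T\cap I')\setminus T'$ and $y\in Q'_{10}$. Move from $y$ along its hyperplane orthogonal to $n$, through the horizontal distance $5000q$ in the direction of $p'-p(t)$. This lowers $y_d-\Pi(y')$ by at least $25q^{3/2}$. By \eqref{e:flat} we reach a point $\tilde y$ with $B(\tilde y,\tau)\subset\Omega'_t$. Now \eqref{e:vert}, \eqref{e:harn} and \eqref{e:Sprime} give
\[
|u\cdot\nu'|+\beta'|u|\le2\beta|u|+v+H/\beta\le v'+G',
\]
where $v'=3v+C_q\int_{Q_{10}}S'$ and $G'=G+2G_1+H/\beta$. This proves (B2).

For (B4), note that $\Psi_{t_+'}(\bar y)\ge2\sigma$. Hence $\int_{t_-}^{t_+'}f(t,z-p\cdot\bar y')\,dt\ge\sigma/6$. Every point contributing to this integral lies on a hyperplane orthogonal to $n$ that meets $\{y'=\bar y'\}$ at a height in $(-8,z)$. Let $\mathcal Z=\{|y'-\bar y'|<\tau,\ -9<y_d<z+\tau\}$. By \eqref{e:harn},
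\[
\frac\sigma6\le C_q\int_{t_-}^{t_+'}\!\!\int_{\mathcal Z}U+\kappa_5+\av{G_1}.
\]
Here $\av{G_1}\le C_q\kappa_1$, since $\Lambda\beta\ge1$. By \eqref{e:Sbound}, for small $\bar\kappa$ the part of $[t_-,t_+']\times\mathcal Z$ outside $\Omega'$ carries $\iint U\ge c_q$. On that part $y_d\ge z-7\tau$ and $F_t(\bar y')\le z+8\tau$. So it lies in $I'\times Q'_1$, which proves (B4).

\step{6}{Choice of the flat point}
We first claim that a given point $y$ is within $\tau$ of $Q'_{10}$ only for a set of flat $\bar y$ of measure at most $Cq^{d+1/2}$. Necessarily $|y'-\bar y'|\le12q$. Fix $\bar y'$ and suppose that the heights $z_1<z_2$ both qualify. The affine function $\Pi_2-\Pi_1+q^{3/2}$ is nonnegative on the ball in \eqref{e:flat}, and is at most $25q^{3/2}$ at $y'$. Hence $z_2-z_1\le50q^{3/2}$, which proves the claim.

Note that $q^{d+1/2}$ is the ratio of the volumes of the two boxes. Write $\av\cdot'$ for the average attached to the new box and to $I'$. Let $\Gamma$ be a line density or a nonnegative function of time. The claim, \eqref{e:sandwich} and \eqref{e:trace} give
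\[
\int_{\rm flat}\av\Gamma'\,d\bar y\le\frac C{q^{3/2}D}\int_I\int_{Q_9\cap\{|y_d-F_t|\le52q^{3/2}\}}\Gamma\le C\av\Gamma .
\]
We apply this to $H$, $G'$, $S'$ and $v'$.

By \eqref{e:sandwich}, $Q'_{10}\subset\Omega_{t_-'}$. By \eqref{e:stay}, a non-erratic particle in $Q'_{10}$ at time $t_-'$ was within $\tau$ of $Q'_{10}$ at time $t_-$. The claim therefore also gives
\[
\int_{\rm flat}\kappa_3'\,d\bar y\le C\kappa_3+C_q(\kappa_0+\kappa_1+\kappa_2).
\]
By Chebyshev's inequality, some flat point satisfies all the required bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:barrier}]
Starting from Lemma~\ref{L:first}, apply Lemma~\ref{L:step} until $\beta<1/\Lambda$. This takes at most $2\log\Lambda/\log(1/q)$ steps. Each step multiplies $\max_j(5C_q)^{-j}\kappa_j$ by at most $C_1+1$. Fix $q$ so small that the total factor is at most $\Lambda^{\gamma/2}$. All errors then stay below $C_q\Lambda^{-\gamma/2}\log\Lambda$, so the iteration is legitimate for large $\Lambda$.

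In the last box, argue as for \eqref{e:Sprime}, with $I\times Q_9$ in place of $\Omega$. Since $\iint_{Q_9}|Eu|\le\Lambda\kappa_1$ and $\beta\Lambda<1$,
\[
\sigma_*\le\int_I\int_{Q_1}U\le C\kappa_4+C\beta\int_I\int_{Q_9}|Eu|\le C(\kappa_4+\kappa_1).
\]
This is false for large $\Lambda$.
\end{proof}

\section{Mixing with little strain}\label{S:constr}

In this section all fields are bounded, divergence-free and in $L^1_tBV_{\rm loc}$. By \cite{Am}, such a field has a unique measure-preserving flow, and bounded solutions of \eqref{e:pde} are unique and carried by this flow. We concatenate fields and reparametrize time freely.

\subsection{Permutations of cubes}
The exponent in the next lemma is the critical one in branched transport \cite{Xi}. The elementary rotations are of the kind used in \cite{De}.

\begin{lemma}\label{L:perm}
Divide a cube of side $1$ or $2$ into $2^{jd}$ equal cubes. Consider a permutation of these cubes by translations that moves a total volume at most $\theta$. It is the time-one map of a field supported in the large cube with $\iint|Db|\le Cj^2\theta^{1-1/d}$.
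\end{lemma}

\begin{proof}
Take the side to be $1$. A multiple of the stream function $\min\{1,\max(x_1^2/a_1^2,x_2^2/a_2^2)\}$ produces a half turn of a rectangle. Turning the union of two adjacent cubes of side $s$, and then each of them, exchanges them at cost $Cs^d$. So two dyadic cubes of side $s$ in a dyadic cube of side $\ell$ can be exchanged, with all other points fixed, at cost $C\ell s^{d-1}$.

We claim that a union $V$ of grid cubes can be turned into a disjoint union of dyadic cubes, fewer than $2^d$ of each size, at cost $Cj|V|^{1-1/d}$. Treat the dyadic cubes $Q$ from small to large. Once the children of $Q$ are done, go through the sizes in increasing order. Whenever $Q$ contains $2^d$ pieces of the same size, use exchanges to fill the parent of one of them, and regard this parent as one piece. At most $C$ exchanges of each size occur, so the cost in $Q$ is at most $C|Q|^{1/d}|V\cap Q|^{1-1/d}$. H\"older's inequality on each of the $j$ generations proves the claim.

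If $|V|$ is a power of $2^{-d}$, the result is a single cube. Children of the unit cube that do not meet $V$ are left fixed. So we can gather, one child after another, the cubes destined for that child and put them in place. Repeating this inside the children realizes any permutation at cost $Cj^2$.

Finally, enlarge the set of moved cubes so that its volume is a power of $2^{-d}$, at most $2^d\theta$. Gather it into one cube, permute inside this cube at cost $Cj^2\theta$, and undo the gathering.
\end{proof}

\subsection{Programs}
Let $K$ be a large even integer, and put
\[
\vartheta=K^{-\frac{d-1}{d+1}},\qquad\eta=K^{-100},\qquad R=1/\eta,\qquad\B=\{|x_2|<1,\ |x_j|<R\text{ for }j\ne2\}.
\]
In this section the cost is computed with the matrix norm $\|A\|=|A^{\rm sym}|+\vartheta|A|$. Let $\sq(s)=\sgn\sin(2\pi s)$. Let $Y_s(x)=x+s\sgn(x_2)e_1$ be the slip along $\{x_2=0\}$. A function is \emph{$\epsilon$-balanced} if it is a finite sum of functions that are bounded by $1$, have integral zero, and are supported on disjoint sets of diameter at most $\epsilon$.

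\begin{definition}
A \emph{program} with parameters $(\Gamma,\epsilon,\lambda)$ consists of a nondecreasing Lipschitz map $s$ of $[0,1]$ onto $[0,K]$ and a field $b$ on $\R^d$ such that:
\begin{enumerate}
\item $b=\dot s(t)\sgn(x_2)e_1$ outside $Y_{s(t)}(\B)$;
\item $\int_0^1\|Db\|\big(\overline{Y_{s(t)}(\B)}\big)\,dt\le\Gamma|\B|$;
\item the flow carries $\sq(x_1/\eta^3)\one_\B$ to within $\lambda|\B|$, in $L^1$, of an $\epsilon$-balanced function on $Y_K(\B)$.
\end{enumerate}
\end{definition}

By (1), the flow of a program maps $\B$ onto $Y_{s(t)}(\B)$. Seen from outside, it is just a slip.

There is a program with parameters $(K,\eta^{11},K\eta)$. Indeed, tile $\B$ by cubes of side $2$, which we call \emph{columns}. In each column use Lemma~\ref{L:perm}, with a grid of side about $\eta^{12}$, to turn the stripes into a checkerboard up to an error $C\eta$. Then slip. The cost per unit volume is at most $C\log^2K+K(2^{-1/2}+\vartheta)(1+K\eta)\le K$.

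\begin{lemma}\label{L:prog}
Suppose there is a program with parameters $(\Gamma,\epsilon,\lambda)$, where $\Gamma\le2K$, $\epsilon\le\eta^{11}$ and $\lambda\le1$. Then there is one with parameters $(\Gamma+C\vartheta\log^3K,\ \epsilon/2,\ \lambda+K^5\eta)$.
\end{lemma}

\begin{proof}
The new program has at most $K^2$ stages. A volume, cost or $L^1$ error arising in one stage is called \emph{negligible} if it is at most $CK^2\eta|\B|$. For a number $h$ close to $1$, fixed below, we call $\{|x_2|<h\}$ the \emph{working zone} and $\{h<|x_2|<1\}$ the \emph{store}.

\step{1}{Two kinds of stage}
Let $\saw(s)=s-\lfloor s\rfloor-\frac12$ and $\Sigma_t(x)=x+tx_2e_1$. Given a mesh $p\le3\eta$, consider for $0\le t\le\bar t$ the motions
\begin{align*}
\text{(sliding)}\qquad&x\mapsto x+t\big(x_2-p\saw(x_2/p)\big)e_1,&&\bar t\le K,\\
\text{(toppling)}\qquad&x\mapsto\Sigma_t\big(x-tp\saw(x_1/p)e_2\big),&&\bar t\le\vartheta .
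\end{align*}
Both agree with $\Sigma_t$ on large scales. They are discontinuous along the \emph{faults} $\{x_2\in p\Z\}$ and $\{x_1\in p\Z\}$, respectively. Near a fault, each is a slip of the two sides by $\pm tp/2$, followed by an affine map. The linear part of this map is the identity for sliding. For toppling it is
\[
A_t=\begin{pmatrix}1-t^2&t\\-t&1\end{pmatrix}
\]
in the $(x_1,x_2)$-plane. This matrix is within $Ct^2$ of a rotation, and the symmetric part of $\dot A_tA_t^{-1}$ is $O(t)$. Hence
\begin{equation}\label{e:frame}
\|\dot A_tA_t^{-1}\|\le C\vartheta,\qquad\|A_tNA_t^{-1}\|\le(1+C\vartheta)\|N\|\quad\text{for every matrix }N .
\end{equation}

We confine these motions to the working zone. Let $g$ be a periodic primitive of $\saw$. Put $\mathcal G=-g(x_2/p)$ for sliding and $\mathcal G=g((x_1-tx_2)/p)$ for toppling. Take $b=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$ with
\[
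\psi=h|x_2|+\chi\Big(\tfrac12(h-|x_2|)_+^2+\zeta(x_2)\,p^2\mathcal G\Big).
\]
The smooth cutoff $\zeta$ goes from $1$ to $0$ on $h-p\le|x_2|\le h$. The function $\chi$ is a smooth cutoff going from $1$ to $0$ on $R-2K\le|x_1|\le R-K$, multiplied by the indicator of $\{|x_j|<R,\ j\ge3\}$.

Outside the working zone this field is a slip with speed $h$. Particles starting in the \emph{core} $\B\cap\{|x_1|<R-4K,\ |x_2|<h-10\eta\}$ follow the motions above exactly. The rest of the working zone has volume $CK\eta|\B|$, and differentiating $\psi$ shows that the cost outside the image of the core is negligible.

\step{2}{The sequence of stages}
We follow a pattern $\sq(\xi\cdot x)$ in the working zone, starting from $\xi=\eta^{-3}e_1$. A \emph{cycle} starts with $\xi=(\xi_1,0)$.

First slide with $\bar t=1$ and $p=\eta^5$. As long as $|\xi|\le C\eta^{-4}$, this changes $\xi$ into $(\xi_1,-\xi_1)$, with a negligible error.

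Next topple repeatedly. At time $\bar t$, toppling maps the strip $jp<x_1<(j+1)p$ by $x\mapsto A_{\bar t}\big(x+\bar tp(j+\frac12)e_2\big)$. If $\bar tp\,\xi_2\in2\Z$, the pattern is therefore transformed exactly as by $A_{\bar t}$. This turns $\xi$ clockwise by $\bar t+O(\bar t^2)$ and multiplies its length by $1+O(\bar t^2)$. With $O(1/\vartheta)$ such stages, each with $\vartheta/4\le\bar t\le\vartheta$, we turn $\xi$ by exactly $3\pi/4$, back to the first axis. At the start of each of them $|\xi_2|\ge c\vartheta\eta^{-3}$. So we can choose $p\in[\eta^2,2\eta^2]$ with $\bar tp\,\xi_2\in2\Z$.

A cycle multiplies $|\xi|$ by $\sqrt2+O(\vartheta)$. After $O(\log K)$ cycles we have $\eta^{-4}\le|\xi|\le2\eta^{-4}$. Let $T=O(\log K)$ be the sum of the durations $\bar t$ of these \emph{preparatory} stages, and set
\[
h=\frac K{K+T}.
\]
The \emph{last} stage is a sliding with $\bar t=K(1-\eta)$, and with $p$ determined by $\bar tp/(2K)=1/(|\xi|\eta^3)$. The total slip is then $K-hK\eta$. We complete it to $K$ by a plain slip, at negligible cost.

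\step{3}{Replacing the faults by programs}
In each stage put $a=\bar tp/(2K)$. In the core, place copies of $a\B$, called \emph{cells}, with their middle planes on the faults. For toppling, the coordinates $x_1$ and $x_2$ of the cells are exchanged. Leave gaps $3Ka$ between neighbouring cells on a fault, so that their closures remain disjoint during the motion. The cells cover all but a fraction $CK\eta$ of the faults. Up to a negligible amount, their volume is $(h\bar t/K)|\B|$.

Parametrize the stage by $t=\bar ts/K$, where $s$ belongs to the given program. In each cell, replace the slip by the flow of that program, scaled by $a$, and keep the affine map that follows. The result is again a measure-preserving flow of a $BV$ field. Particles outside the cells move as before. By the choice of $h$, the cells of all stages have total volume at most
\begin{equation}\label{e:volume}
h\Big(\frac TK+1\Big)|\B|=|\B|,
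\end{equation}
up to negligible amounts.

\step{4}{Loading and unloading}
In the last stage the pattern has period $a\eta^3$. So the cells can be placed to contain exactly the stripes that the program requires.

In a preparatory stage we add two permutations, on a dyadic grid of side about $\eta^{10}$. They act in each column that lies in $\{|x_j|<R-7K,\ j\ne2\}$. Before the stage, we permute grid cubes inside the cells, so as to create the required stripes there. After the stage, we exchange the grid cubes in the displaced cells with those in a fresh layer of the store, of thickness $h\bar t/K$ on each side. The cubes coming from the store are placed so as to complete the new pattern $\sq(\xi\cdot x)$. The store has room for all these layers, since $hT/K=1-h$.

These permutations exist up to negligible errors, for three reasons. All periods are at least $\eta^9$, so the grid cubes that meet a discontinuity or a boundary have negligible volume. In each column, the cells and the layer have the same volume up to $CK\eta$. Finally, each pattern involved oscillates along the faults, or along the layer, with period at most $\eta$; so its two signs occupy equal volumes in each column, up to $CK\eta$.

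The balanced pieces produced in a cell have diameter at most $2a\epsilon\le\epsilon/2$. Those cut by the grid during unloading have negligible volume, because $\epsilon\le\eta^{11}$. The others are only translated from then on. All errors are transported without change of $L^1$ norm. At the end, the store and the working zone are both filled with the output of cells. By \eqref{e:volume}, property (3) holds with $\epsilon/2$ and $\lambda+K^5\eta$.

\step{5}{The cost}
We count per unit volume of $\B$. By \eqref{e:frame} and \eqref{e:volume}, the inserted programs cost at most $\Gamma+C\vartheta\Gamma T/K$, and the affine motions cost at most $C\vartheta T$. The uncovered parts of the faults are negligible. By Lemma~\ref{L:perm}, the permutations cost at most
\[
C\log^3K\Big(\frac1\vartheta\Big(\frac\vartheta K\Big)^{1-1/d}+K^{-1+1/d}\Big)\le C\vartheta\log^3K,
\]
by the choice of $\vartheta$. The total is at most $\Gamma+C\vartheta\log^3K$.
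\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{T:main}]
Apply Lemma~\ref{L:prog} a number of times equal to
\[
N=\big\lfloor cK^{2d/(d+1)}/\log^3K\big\rfloor .
\]
This gives a program with parameters $(2K,2^{-N},K^7\eta)$.

On $\T^d$ put $a=\eta^2$, and take the field $a\dot s\sgn(x_2-2ja)e_1$ on each layer $|x_2-2ja|<a$. Fill all but $CK\eta$ of the torus with cells $a\B$ centred on the middle planes of these layers. Load the cells from $\varrho_0=\sq(x_1)$ by one permutation, and run the program in each. The cost is at most $CK$. The final density is within $K^8\eta$ of a $2^{-N}$-balanced function.

Let $m=\lfloor N/2\rfloor$. Call a dyadic cube of side $2^{-m}$ \emph{bad} if the mean of $\varrho$ on it exceeds $1/100$ in modulus. Bad cubes have total volume at most $C(K^8\eta+2^{m-N})\le K^{-90}$. Permute them with other cubes so that each dyadic cube of side $2^{4-m}$ contains at most one bad cube. By Lemma~\ref{L:perm} this costs at most $CN^2K^{-45}\le1$. Now the mean of $\varrho$ on every dyadic cube of side $2^{4-m}$ has modulus at most $1/50$.

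Mollify the field in space and time. This does not increase $\iint|Eb|$. By uniqueness the final densities converge weakly, so for a fine mollification the means are at most $1/25$. The resulting smooth field mixes to every scale $\eps\ge C2^{-m}$. Given $\eps$, take the smallest $K$ with $N\ge4|\log\eps|$. Then $K=|\log\eps|^{(d+1)/(2d)+o(1)}$.
\end{proof}

\section{The lower bound, and uniqueness for the continuity equation}\label{S:appl}

Let $b\in L^1([0,1];BD(\T^d))$ be divergence-free, and let $\mu=|Eb|$, viewed as a measure on $[0,1]\times\T^d$. An \emph{incompressible flow} of $b$ is a probability measure $\pi$ on integral curves $X$ of $b$ such that $X(t)$ is uniformly distributed for every $t$. We write $\chi_r=\one_{B_r}/|B_r|$.

\begin{theorem}\label{T:spread}
Let $0<\gamma<1/2$, $\theta>0$ and $\Lambda\ge\Lambda_1(d,\gamma,\theta)$. Suppose that $\mu$ has total mass at most $\Lambda^{1-2\gamma}$. Let $\pi$ be an incompressible flow, let $A\subset\T^d$ be closed, and let $\varrho_1$ be the density of $X(1)$ on the event $\{X(0)\in A\}$. Then there is $r\in[e^{-\Lambda^2/2},1/\Lambda]$ such that
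\[
\big|\{\varrho_1*\chi_{r/2}\ge\theta\}\big|\le\big|\{\dist(\cdot,A)\le4r\}\big|+\theta .
\]
\end{theorem}

\begin{proof}
\step{1}{Choice of the scale}
Let $r_k=\Lambda^{-Pk}$ and $J=\lfloor\Lambda^2/(2P\log\Lambda)\rfloor$. Let $b_{J+1}$ be a spatial mollification of $b$ at a sufficiently small scale, and define $b_k=b_{k+1}*\chi_{4r_k}$ for $1\le k\le J$. Then $b_{k+1}=b*\varphi_k$, where $\varphi_k$ is a smooth probability density supported in $B_{5r_{k+1}}$. The Korn--Poincar\'e inequality gives $\|f-f*\chi_s\|_1\le Cs\|Ef\|_1$, so
\begin{equation}\label{e:moll}
\iint|b-b_{k+1}|\le Cr_{k+1}\Lambda^{1-2\gamma}.
\end{equation}

Let $\mathcal A=\{X:X(0)\in A\}$. For a Borel set $W\subset\mathcal A$, let $N_s(W)$ be the open set of points $(t,x)$ such that $|x-X(t)|<s$ for some $X\in W$. Put
\[
m(s)=\inf_W\big\{\mu(N_s(W))+\Lambda\,\pi(\mathcal A\setminus W)\big\}.
\]
Both $m(10r_k)$ and $\iint|Eb_k|$ are monotone in $k$, with values in $[0,\Lambda^{1-2\gamma}]$. So for some $k\le J$,
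\begin{equation}\label{e:pigeon}
\big[m(10r_k)-m(10r_{k+1})\big]+\iint\big(|Eb_{k+1}|-|Eb_k|\big)\le\omega:=\frac{2\Lambda^{1-2\gamma}}J\le\frac{C\delta^2\log\Lambda}\Lambda .
\end{equation}
Put $r=r_k$ and $\bar b=b_{k+1}$. Choose $W$ attaining $m(10r)$ up to $\omega$, and mark its elements. Then $\pi(\mathcal A\setminus W)\le2\delta^2$.

\step{2}{Strain needs marked particles}
For a Borel set $\Omega\subset N_{10r}(W)$, let $W[\Omega]$ consist of the marked curves with $\dist(X(t),\Omega_t)<10r_{k+1}$ for some $t$. We have
\[
N_{10r_{k+1}}\big(W\setminus W[\Omega]\big)\subset N_{10r}(W)\setminus\Omega .
\]
Using $W\setminus W[\Omega]$ as a competitor for $m(10r_{k+1})$, we deduce from \eqref{e:pigeon} that
\begin{equation}\label{e:fuel}
\mu(\Omega)\le\Lambda\,\pi(W[\Omega])+2\omega .
\end{equation}
Take a maximal disjoint family of such sets with $\mu(\Omega)>2\Lambda\pi(W[\Omega])$. It is countable; let $\Omega^*$ be its union. By \eqref{e:fuel}, $\mu(\Omega^*)\le4\omega$. By maximality, $\mu(\Omega\setminus\Omega^*)\le2\Lambda\pi(W[\Omega])$ for every $\Omega$.

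Let $\bar w=(\mu|_{\Omega^*})*\varphi_k$. For an open set $\Omega\subset N_{8r}(W)$, write $\Omega^+$ for its spatial $5r_{k+1}$-neighbourhood. Then
\begin{equation}\label{e:fuel2}
\iint_\Omega|E\bar b|\le2\Lambda\,\pi(W[\Omega^+])+\iint_\Omega\bar w .
\end{equation}

\step{3}{Moving frames}
Let $Z(t,z)$ be the flow of $\bar b*\chi_{r/2}$, which preserves Lebesgue measure. For each $z$ use the coordinates $x=Z(t,z)+rO(t)y$. The rotation $O(t)$ is chosen so that $\dot OO^T$ is the angular velocity of the $L^2(B_{r/2}(Z))$-projection of $\bar b$ on the rigid motions.

Let $u$ be the velocity $\bar b$ seen in this frame, and let $\tilde u=r^{-1}O^T(b-\bar b)$ and $w=\bar w$. Take $r^{-d}\pi$ as the volume. Then (A1) holds. Averaging over $z$, and using \eqref{e:moll} and \eqref{e:pigeon}, we bound the means of the four quantities in (A2) by
\[
C\delta^2\Lambda,\qquad C\omega,\qquad C\delta^2\Lambda^{1-P},\qquad C\omega,
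\]
respectively. So, outside a set of $z$ of measure at most $\theta$, (A2) holds, and the curves of $\mathcal A\setminus W$ fill less than a fraction $\theta/2$ of $B_{r/2}(Z(1,z))$ at time $1$.

Take such a $z$ with $\dist(z,A)>4r$. Let $t_*$ be the last time at which $B_{4r}(Z)$ contains no marked particle, and let $t^*=1$. After $t_*$ this ball lies in $N_{8r}(W)$, so \eqref{e:fuel2} gives (A4). Theorem~\ref{T:barrier} now gives $\varrho_1*\chi_{r/2}(Z(1,z))\le\theta/2+C/\Lambda<\theta$. Since $Z(1,\cdot)$ preserves measure, the theorem follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{T:main}]
We may assume $\alpha>0$. Put $\gamma=\frac12-\alpha$ and $\Lambda=|\log\eps|^{1/2}$. Suppose that $b$ mixes to scale $\eps$ with cost at most $|\log\eps|^\alpha=\Lambda^{1-2\gamma}$. Apply Theorem~\ref{T:spread} with $A=\{0\le x_1\le1/2\}$ and $\theta=1/4$. Since $r\ge\sqrt\eps$, mixing implies $\varrho_1*\chi_{r/2}\ge1/4$ everywhere. Hence $1\le\frac12+8r+\frac14$, which is false for small $\eps$.
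\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:BD}]
We use the superposition principle \cite[Theorem~8.2.1]{AGS}: a nonnegative bounded solution of \eqref{e:pde} with $b\in L^1$ is the family of time marginals of a measure on integral curves. Applied to the constant solution $1$, it gives an incompressible flow.

Let $\pi$ be any incompressible flow. In Theorem~\ref{T:spread}, let $\Lambda\to\infty$ and then $\theta\to0$. We get $|\{\varrho_1>0\}|\le|A|=\int\varrho_1$. Since $0\le\varrho_1\le1$, the function $\varrho_1$ takes only the values $0$ and $1$. But $\varrho_1$ is the conditional probability of $\{X(0)\in A\}$ given $X(1)$. As $A$ is arbitrary, $X(0)$ is almost surely a function of $X(1)$.

The same argument applies on every interval $[0,t]$, in both directions of time. Thus $\pi$ is induced by a flow $\boldsymbol X$ of essentially invertible maps. The average of two incompressible flows is again one, so it is also induced by a single flow of maps. Hence $\pi$ and $\boldsymbol X$ are unique.

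Formula \eqref{e:lag} defines a bounded solution. Conversely, let $\varrho$ be a bounded solution; we may assume $0\le\varrho\le1$. The measures on curves representing $\varrho$ and $1-\varrho$ add up to an incompressible flow, which must be $\pi$. The first measure is therefore concentrated on the curves $\boldsymbol X(\cdot,x)$, and \eqref{e:lag} follows.
\end{proof}

\end{document}
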